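\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\L{{\mathcal L}}
\def\N{{\mathcal N}}
\def\R{{\mathcal R}}
\def\g{{\mathfrak g}}
\def\bA{{\mathbf A}}
\def\ez{\varepsilon}
\def\lz{\lambda}
\def\Re{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf The square root of the Laplacian on complete manifolds for $1<q<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\begin{minipage}{13cm}\small
\noindent{\bf Abstract}.
Let $M$ be a complete Riemannian manifold with Laplace--Beltrami operator $\L$, and let $1<q<2$. With no hypothesis on curvature, volume growth or the heat kernel, we prove that
$$\|\L^{1/2}f\|_q^q\sim\int_0^\infty\lz^{q-1}\inf_g\big(\mu\{f\ne g\}+\lz^{-2}\|\nabla g\|_2^2\big)\,d\lz ,$$
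with constants depending only on $q$. This gives a necessary and sufficient condition for the equivalence of $\|\nabla f\|_q$ and $\|\L^{1/2}f\|_q$. It follows that the equivalence is invariant under quasi-isometric changes of metric and, in bounded geometry, under rough isometries. We also obtain a perturbation theorem for the Riesz transform for $p>2$, and determine when the equivalence survives the gluing of mixed ends. The formula holds for every generator of a semigroup contractive on $L^1$ and $L^\infty$. Hence an $L^2$ inequality between two such generators always extends to $L^q$.

\medskip
\noindent{\it Mathematics Subject Classification.} Primary 42B20; Secondary 58J35, 47D07, 46E35.

\noindent{\it Key words and phrases.} Riesz transform, reverse inequality, quasi-isometry, contraction semigroup, connected sum.
\end{minipage}\end{center}

\tableofcontents

\section{Introduction}
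A Riemannian manifold carries two natural first order Sobolev norms, $\|\nabla f\|_q$ and $\|\L^{1/2}f\|_q$. The first is visibly geometric, while the second is defined through the heat semigroup. This paper expresses the second in terms of the gradient and the measure alone, for $1<q<2$ and on every complete manifold. We fix the framework first.

\subsection{Setting}
Let $M$ be a complete connected Riemannian manifold, with distance $d$, measure $\mu$, gradient $\nabla$ and non-negative Laplace--Beltrami operator $\L$. Put $V(x,r)=\mu(B(x,r))$. The domain of $\L^{1/2}$ in $L^2$ is $W^{1,2}(M)$, and $\|\L^{1/2}f\|_2=\|\nabla f\|_2$.

The Riesz transform $\R=\nabla\L^{-1/2}$ is the partial isometry that vanishes on $\ker\L$ and satisfies $\nabla=\R\L^{1/2}$. Condition $(R_p)$ means that $\R$ is bounded on $L^p$. The reverse inequality is
$$\|\L^{1/2}f\|_q\le C\|\nabla f\|_q,\qquad\forall f\in C_c^\infty(M).\eqno(RR_q)$$
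Since $\L^{1/2}=\R^*\nabla$, condition $(R_p)$ implies $(RR_{p'})$, where $p'=p/(p-1)$.

For $f\in W^{1,2}(M)$, $\lz>0$ and $1<q<2$, define
\begin{equation}\label{def}
\Lambda(f,\lz)=\inf_{g\in W^{1,2}(M)}\big(\mu\{f\ne g\}+\lz^{-2}\|\nabla g\|_2^2\big),\qquad
\N_q(f)=\Big(\int_0^\infty\lz^{q-1}\Lambda(f,\lz)\,d\lz\Big)^{1/q}.
\end{equation}
Thus $\Lambda$ measures how far the energy of $f$ can be lowered by changing $f$ on a small set, as in Lusin's theorem.

More generally, let $(X,\mu)$ be a $\sigma$-finite measure space. We call an operator $S$ on complex $L^2(X)$ {\it admissible} if $-S$ generates a strongly continuous semigroup $(T_t)$ such that
$$\|T_tf\|_r\le\|f\|_r,\qquad\forall f\in L^2\cap L^r,\ t>0,\ r\in\{1,\infty\}.$$
Neither symmetry nor positivity is required. We define $\Lambda^S$ and $\N_q^S$ by \eqref{def}, with the domain $D(S)$ in place of $W^{1,2}(M)$ and $\|Sg\|_2$ in place of $\|\nabla g\|_2$. By subordination, $\L^\alpha$ is admissible for $0<\alpha\le1$. For $S=\L^{1/2}$ we recover \eqref{def}.

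Two metrics $\g,\g'$ on $M$ are {\it quasi-isometric} if $C^{-1}\g\le\g'\le C\g$. A map $\Phi:M\to M'$ is a {\it rough isometry} if
$$C^{-1}d(x,y)-C\le d'(\Phi(x),\Phi(y))\le Cd(x,y)+C$$
and every point of $M'$ lies within distance $C$ of $\Phi(M)$. By {\it bounded geometry} we mean that the Ricci curvature is bounded below and $\inf_xV(x,1)>0$.

Finally, let $M_1,\dots,M_\ell$, $\ell\ge2$, be complete, connected and non-compact. As in \cite{GS}, $M=M_1\#\cdots\#M_\ell$ means that $M$ is the disjoint union of a compact set $E_0$ and of open sets $E_i$ isometric to $M_i\setminus K_i$, with $K_i$ compact. A manifold is {\it non-parabolic} if $\|f\|_{L^2(K)}\le C_K\|\nabla f\|_2$ for all compact sets $K$ and all $f\in W^{1,2}$. It satisfies $(LY)$ if its heat kernel obeys two-sided Gaussian bounds. This is equivalent to volume doubling together with the scale-invariant $L^2$-Poincar\'e inequality; see \cite{SC}.

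\subsection{Main result and state of the art}
Strichartz \cite{Str} asked for which $M$ and $q$ the two Sobolev norms are equivalent. Bakry \cite{Bak} proved the equivalence for all $1<q<\infty$ under non-negative Ricci curvature. Coulhon and Duong \cite{CD99} proved $(R_q)$ for $1<q<2$ under doubling and a Gaussian upper bound, and conjectured in \cite{CD03} that no hypothesis is needed. Connected sums, where doubling may fail, were treated in \cite{HS,JLL}, and the case of mixed ends by Li, Shen and Wang \cite{LSW}.

The conjecture was recently proved by Chen, Jiang, Li and Li \cite{CJLL}. They used the obstacle decomposition with which Ouyang, Spector and Stockdale \cite{OSS} had solved Stein's dimension-free weak type problem; see also \cite{Ouh}. For $(R_p)$ with $p>2$ we refer to \cite{ACDH,CDLY}.

For $1<q<2$, Strichartz's question is therefore reduced to $(RR_q)$. This inequality can fail, for example in Vicsek-type geometries \cite{CCFR}. Auscher and Coulhon \cite{AC} derived it from doubling and Poincar\'e inequalities, and further sufficient conditions appear in \cite{DR,He2,He3}. To our knowledge, no criterion valid on all complete manifolds was available, and it was not known whether $(RR_q)$ is a quasi-isometry invariant.

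Our main theorem identifies the norm $\|\L^{1/2}f\|_q$ itself.

\begin{thm}\label{main}
Let $1<q<2$. There is a constant $C_q$ such that, on every complete Riemannian manifold,
$$C_q^{-1}\N_q(f)\le\|\L^{1/2}f\|_q\le C_q\N_q(f),\qquad\forall f\in W^{1,2}(M),$$
where infinite values are allowed. Consequently, $\|\nabla f\|_q\sim\|\L^{1/2}f\|_q$ on $C_c^\infty(M)$ if and only if $\N_q(f)\le C\|\nabla f\|_q$ on $C_c^\infty(M)$.
\end{thm}

It is a case of the following general principle.

\begin{thm}\label{general}
Let $1<q<2$. There is a constant $C_q$ with the following properties.
\begin{enumerate}
\item[\rm(i)] If $S$ is admissible, then $C_q^{-1}\N_q^S(f)\le\|Sf\|_q\le C_q\N^S_q(f)$ for all $f\in D(S)$.
\item[\rm(ii)] If $S_1,S_2$ are admissible on the same measure space, $D(S_2)\subset D(S_1)$, and $\|S_1f\|_2\le\|S_2f\|_2$ on $D(S_2)$, then
$$\|S_1f\|_q\le C_q\|S_2f\|_q,\qquad\forall f\in D(S_2).$$
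\end{enumerate}
\end{thm}

The heat kernel does not appear in \eqref{def}. This leads to three stability theorems.

\begin{thm}\label{invariance}
Let $1<q<2$.
\begin{enumerate}
\item[\rm(i)] Let $\L,\L'$ be the Laplacians of two complete quasi-isometric metrics on $M$, and let $0<\alpha\le1/2$. Then $\|\L^\alpha f\|_q\sim\|\L'^\alpha f\|_q$ for all $f\in W^{1,2}(M)$. In particular, $(RR_q)$ holds for both metrics or for neither.
\item[\rm(ii)] If $M$ and $M'$ have bounded geometry and are roughly isometric, then $(RR_q)$ holds on both or on neither.
\end{enumerate}
\end{thm}

\begin{thm}\label{perturbation}
Let $(M,\g)$ be complete and satisfy $(R_p)$ for some $2<p<\infty$. Let $\g'$ be another smooth metric on $M$.
\begin{enumerate}
\item[\rm(i)] If $\g'$ is quasi-isometric to $\g$, then $(M,\g')$ satisfies $(R_s)$ for some $s>2$.
\item[\rm(ii)] There is $\delta>0$, depending only on $p$, $\dim M$ and $\|\R\|_{p\to p}$, such that $(M,\g')$ satisfies $(R_p)$ whenever $(1+\delta)^{-1}\g\le\g'\le(1+\delta)\g$ outside a compact set.
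\end{enumerate}
\end{thm}

\begin{thm}\label{ends}
Let $M=M_1\#\cdots\#M_\ell$ and $1<q<2$. Suppose that each $M_i$ is of one of the following types, and that the first type occurs:
\begin{enumerate}
\item[\rm(i)] $M_i$ is non-parabolic;
\item[\rm(ii)] $M_i$ satisfies $(LY)$, and $V_i(o_i,r)\sim r^{n_i}$ for $r\ge1$, for some $o_i\in M_i$ and $0<n_i\le2$.
\end{enumerate}
Assume that $(RR_q)$ holds on every $M_i$. Then it holds on $M$ if and only if $q\ne n_i$ for every $M_i$ of type {\rm(ii)}.
\end{thm}

\begin{rem}\rm
\begin{enumerate}
\item[(i)] The bound $\N_q(f)\lesssim\|\L^{1/2}f\|_q$ is a reformulation of the obstacle decomposition of \cite{OSS,CJLL}. Those papers apply the decomposition to a local operator, the gradient. What is new here is the converse bound: the decomposition loses no information, and it controls non-local operators too. Lusin approximation by Lipschitz functions was related to $\L^{1/2}$ under curvature assumptions in \cite{ABT}.

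\item[(ii)] Theorem \ref{general} (ii) fails for every exponent larger than $2$; see Remark \ref{sharp}. It has new consequences even in $\mathbb R^n$; see Corollary \ref{euclid}.

\item[(iii)] Theorem \ref{perturbation} (ii) applies whenever $|\g'-\g|_\g\to0$ at infinity, at any rate. The perturbation theorems of Coulhon and Dungey \cite{CDu} and of Jiang and Lin \cite{JL} require heat kernel bounds, together with integrability or a rate of decay of the perturbation.

\item[(iv)] The two types in Theorem \ref{ends} cover the ends considered in \cite{LSW}. He \cite{He2} proved that $(RR_q)$ is stable under gluing when the summands have a common Sobolev dimension larger than $2$. An exceptional exponent of the same kind as ours appears in his study of the broken line \cite{He1}.

\item[(v)] For each $n\in(1,2)$ there is a surface of revolution with non-negative curvature and volume growth $r^n$. Multiply finitely many of these by a circle and glue them to $\mathbb R^3$. By \cite{Bak} and Theorem \ref{ends}, the set of $q\in(1,2)$ for which $(RR_q)$ fails can be any non-empty finite set.
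\end{enumerate}
\end{rem}

\subsection{Plan of the paper}
Section 2 contains preliminaries, and Section 3 two estimates for contraction semigroups. In Section 4 we turn these into mapping properties of $\N_q^S$. Theorems \ref{main} and \ref{general} are proved in Section 5, Theorems \ref{invariance} and \ref{perturbation} in Section 6, and Theorem \ref{ends} in Section 7.

We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for the two-sided bound. In Sections 3 and 4 the implicit constants depend only on $q$. In Sections 6 and 7 they may also depend on the geometric data. The mean of $f$ over a set $E$ is $f_E$. Throughout, $1<q<2$.

\section{Preliminaries}
\subsection{Some basic notation}
Let $S$ be admissible. By the Riesz--Thorin theorem, $T_t$ is a contraction on $L^2$. Hence $\Re\langle Su,u\rangle\ge0$ on $D(S)$, and
\begin{equation}\label{res}
\|(S+\ez)^{-1}\|_{2\to2}\le\ez^{-1},\qquad\|S(S+\ez)^{-1}\|_{2\to2}\le1,\qquad\forall\ez>0.
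\end{equation}
Since $\Lambda^S(f,\cdot)$ is non-increasing,
\begin{equation}\label{dyadic}
\N^S_q(f)^q\sim\sum_{j\in\mathbb Z}2^{jq}\Lambda^S(f,2^j).
\end{equation}
If this quantity is finite and $\eta>0$, we can therefore choose $g_j\in D(S)$ and $m_j>0$ such that
\begin{equation}\label{approx}
\mu\{f\ne g_j\}\le m_j,\qquad\|Sg_j\|_2\le2^jm_j^{1/2},\qquad\sum_{j\in\mathbb Z}2^{jq}m_j\lesssim\N_q^S(f)^q+\eta.
\end{equation}

\subsection{Some facts about the reverse inequality}
\begin{lem}\label{extend}
If $(RR_q)$ holds, then the same inequality holds for all $f\in W^{1,2}(M)$.
\end{lem}
\begin{proof}
We may assume that $f$ is real and $\nabla f\in L^q$. The function $f_\delta=\operatorname{sgn}(f)(|f|-\delta)_+$ vanishes outside a set of finite measure, so it lies in $W^{1,2}\cap W^{1,q}$. By completeness, it is a limit of functions in $C_c^\infty(M)$ in both norms at once. Moreover, $f_\delta\to f$ in $W^{1,2}$ as $\delta\to0$, and $|\nabla f_\delta|\le|\nabla f|$. Since $\L^{1/2}:W^{1,2}\to L^2$ is continuous, two applications of Fatou's lemma give the result.
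\end{proof}

We also use the following consequence of \cite{Bak}. If the Ricci curvature is bounded below, then
\begin{equation}\label{bakry}
\|\L^{1/2}f\|_q\le C(\|\nabla f\|_q+\|f\|_q),\qquad\forall f\in C_c^\infty(M).
\end{equation}

\section{Basic estimates for contraction semigroups}
In this section $S$ is admissible, with semigroup $(T_t)$.

\subsection{Functions with small support}
Although $S$ need not be local, at least half of the $L^1$ norm of $Sa$ lies where $a\neq0$. This is a form of Kato's inequality.

\begin{lem}\label{support}
Let $a\in D(S)$, and suppose that $E=\{a\ne0\}$ has finite measure. Then
$$\|Sa\|_1\le2\mu(E)^{1/2}\|Sa\|_2.$$
\end{lem}
\begin{proof}
We have $a\in L^1$ and $\|T_ta\|_1\le\|a\|_{L^1(E)}$. Since $a=0$ outside $E$,
$$\|a-T_ta\|_{L^1(X\setminus E)}=\|T_ta\|_{L^1(X\setminus E)}\le\|a\|_{L^1(E)}-\|T_ta\|_{L^1(E)}\le\|a-T_ta\|_{L^1(E)}.$$
Thus $\|a-T_ta\|_1\le2\mu(E)^{1/2}\|a-T_ta\|_2$. Divide by $t$ and let $t\to0$. The quotients converge to $Sa$ in $L^2$, so Fatou's lemma applies along a subsequence.
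\end{proof}

\subsection{An accretivity estimate}
Fix $\lz>0$. Let $P$ be the nearest point projection of $\mathbb C$ onto the disc $\{|z|\le\lz\}$, and put $\beta_n(z)=P(nz)$. Recall that $I-P$ is $1$-Lipschitz and that
\begin{equation}\label{proj}
\Re\big((z-Pz)\overline{(Pz-b)}\big)\ge0,\qquad\forall z\in\mathbb C,\ |b|\le\lz.
\end{equation}

\begin{lem}\label{accretive}
For all $u\in D(S)$ and $n\ge1$, we have $\Re\langle Su,\beta_n(u)\rangle\ge0$.
\end{lem}
\begin{proof}
For $s>0$, write $u=u_1+u_2$ with $|u_1|=(|u|-s)_+$ and $|u_2|\le s$. The two contraction properties give
$$\int(|T_tu|-s)_+\,d\mu\le\|T_tu_1\|_1\le\int(|u|-s)_+\,d\mu.$$
The function $J(z)=n\int_0^{\lz/n}(|z|-s)_+\,ds$ is convex on $\mathbb C$, has gradient $\beta_n(z)$, and satisfies $J(z)\le n|z|^2/2$. Therefore
$$\Re\langle u-T_tu,\beta_n(u)\rangle\ge\int J(u)\,d\mu-\int J(T_tu)\,d\mu\ge0.$$
Divide by $t$ and let $t\to0$.
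\end{proof}

\section{Mapping properties of the Lusin functional}
\subsection{The obstacle decomposition}
The next proposition is the decomposition of \cite{OSS,CJLL} in the form that we need. We prove it by the classical penalization method; compare \cite{BS}.

\begin{prop}\label{obstacle}
Let $S$ be admissible, $f\in D(S)$ and $h=Sf$. Then
$$\Lambda^S(f,\lz)\le\frac2{\lz^2}\int_{\{|h|\le\lz\}}|h|^2\,d\mu+\frac4\lz\int_{\{|h|>\lz\}}|h|\,d\mu,\qquad\forall\lz>0.$$
Consequently,
$$\N_q^S(f)^q\le\Big(\frac2{2-q}+\frac4{q-1}\Big)\|Sf\|_q^q.$$
\end{prop}
\begin{proof}
Write $h_0=h\chi_{\{|h|\le\lz\}}$, $h_1=h-h_0$ and $B=\|h_0\|_2^2+2\lz\|h_1\|_1$. Note that $B<\infty$ because $h\in L^2$. Fix $\ez>0$.

{\bf Step 1: The penalized equation.}
By \eqref{res}, the map
$$u\mapsto(S+\ez+n)^{-1}\big(h+nu-\beta_n(u)\big)$$
is a contraction of $L^2$ with constant $n/(n+\ez)$. Its fixed point $u_n\in D(S)$ satisfies
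\begin{equation}\label{pen}
(S+\ez)u_n+b_n=h,\qquad b_n=\beta_n(u_n).
\end{equation}
Pair \eqref{pen} with $b_n$. By Lemma \ref{accretive} and the inequality $\Re\langle u_n,b_n\rangle\ge0$,
$$\|b_n\|_2^2\le\Re\langle h,b_n\rangle\le\|h_0\|_2\|b_n\|_2+\lz\|h_1\|_1.$$
Hence $\|b_n\|_2^2\le B$.

{\bf Step 2: The exceptional set.}
Put $w_n=u_n-b_n/n$. By \eqref{proj}, $\Re\langle b_n-b_m,w_n-w_m\rangle\ge0$. Subtracting two instances of \eqref{pen}, we obtain
$$\ez\|u_n-u_m\|_2^2\le-\Re\langle b_n-b_m,u_n-u_m\rangle\le-\Re\Big\langle b_n-b_m,\frac{b_n}n-\frac{b_m}m\Big\rangle\le2B\Big(\frac1n+\frac1m\Big).$$
So $u_n$ converges to some $u$ in $L^2$, and almost everywhere along a subsequence. At almost every point where $u\ne0$, we have $|b_n|=\lz$ for all large $n$ in this subsequence. Fatou's lemma gives $\lz^2\mu\{u\ne0\}\le B$.

{\bf Step 3: The energy.}
Since $u_n=(S+\ez)^{-1}(Sf-b_n)$, we have
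$$S(f-u_n)=S(S+\ez)^{-1}(\ez f+b_n).$$
By \eqref{res}, $\|S(f-u_n)\|_2\le\ez\|f\|_2+B^{1/2}$. The graph of $S$ is weakly closed, so $g=f-u$ belongs to $D(S)$ and obeys the same bound. Thus
$$\lz^2\Lambda^S(f,\lz)\le B+(\ez\|f\|_2+B^{1/2})^2.$$
Letting $\ez\to0$ proves the first assertion. The second follows by Fubini's theorem.
\end{proof}

\subsection{A transfer principle}
The following summation argument is real interpolation with the measure of the support as one endpoint, in the spirit of \cite{PS}.

\begin{prop}\label{transfer}
Let $S$ be admissible. Let $U$ be a linear map from $D(S)$ to square integrable functions, or vector fields, on a measure space $(Y,\nu)$. Suppose that, for some $\kappa>0$ and all $a\in D(S)$,
\begin{equation}\label{hyp}
\|Ua\|_2\le\kappa\|Sa\|_2,\qquad\|Ua\|_1\le\kappa\,\mu\{a\ne0\}^{1/2}\|Sa\|_2,
\end{equation}
the second bound being required only when $\mu\{a\neq0\}<\infty$. Then $\|Uf\|_q\lesssim\kappa\,\N_q^S(f)$ for all $f\in D(S)$.
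\end{prop}
\begin{proof}
We may assume that $\kappa=1$ and $\N_q^S(f)<\infty$. Take $g_j$ and $m_j$ as in \eqref{approx}. The difference $g_{j+1}-g_j$ vanishes outside a set of measure at most $m_j+m_{j+1}$. By \eqref{hyp},
$$\|U(g_{j+1}-g_j)\|_1\lesssim2^j(m_j+m_{j+1}).$$
Also,
$$\|U(f-g_j)\|_1\le m_j^{1/2}\|Sf\|_2+2^jm_j,$$
which tends to $0$ as $j\to\infty$, because $2^{jq}m_j$ is bounded and $q>1$. Telescoping yields
$$\|U(f-g_k)\|_1\lesssim\sum_{j\ge k}2^jm_j,\qquad\forall k\in\mathbb Z.$$
Apply Chebyshev's inequality to $Ug_k$ in $L^2$ and to $U(f-g_k)$ in $L^1$. This gives
$$\nu\{|Uf|>2^{k+1}\}\lesssim m_k+2^{-k}\sum_{j\ge k}2^jm_j.$$
Therefore
$$\|Uf\|_q^q\lesssim\sum_k2^{k(q-1)}\sum_{j\ge k}2^jm_j\lesssim\sum_j2^{jq}m_j\lesssim\N_q^S(f)^q+\eta,$$
and $\eta>0$ is arbitrary.
\end{proof}

\section{Proof of the main result}
\subsection{Proof of Theorems \ref{main} and \ref{general}}
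{\bf Step 1: The norm of one generator.} Proposition \ref{obstacle} gives $\N_q^S(f)\lesssim\|Sf\|_q$. By Lemma \ref{support}, $U=S$ satisfies \eqref{hyp} with $\kappa=2$, so Proposition \ref{transfer} gives the converse. This proves Theorem \ref{general} (i).

{\bf Step 2: Comparison of two generators.} Apply Lemma \ref{support} to $S_1$. It shows that \eqref{hyp} holds with $S=S_2$, $U=S_1$ and $\kappa=2$. Hence $\|S_1f\|_q\lesssim\N_q^{S_2}(f)\lesssim\|S_2f\|_q$, which is Theorem \ref{general} (ii).

{\bf Step 3: Completion of the proof.} The norm equivalence in Theorem \ref{main} is the case $S=\L^{1/2}$ of Step 1. Since $\nabla a=0$ almost everywhere on $\{a=0\}$, the map $U=\nabla$ also satisfies \eqref{hyp}. Thus
\begin{equation}\label{riesz}
\|\nabla f\|_q\lesssim\N_q(f)\lesssim\|\L^{1/2}f\|_q,\qquad\forall f\in W^{1,2}(M),
\end{equation}
which is the $L^q$ estimate of \cite{CJLL}. The last assertion of Theorem \ref{main} follows. \qed

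\subsection{First consequences}
On every complete manifold, the norm $\|\L^{1/2}f\|_q$ is dominated by the Haj{\l}asz norm of \cite{Haj}.

\begin{cor}\label{hajlasz}
Let $f\in C_c^\infty(M)$ and $0\le G\in L^q(M)$. Suppose that
$$|f(x)-f(y)|\le d(x,y)(G(x)+G(y)),\qquad\forall x,y\in M.$$
Then $\|\L^{1/2}f\|_q\le C_q\|G\|_q$.
\end{cor}
\begin{proof}
We may take $f$ real. It is $2\lz$-Lipschitz on $F=\{G\le\lz\}$. Extend $f|_F$ to a bounded $2\lz$-Lipschitz function $g$ on $M$. Since $\mu(M\setminus F)<\infty$, we have $g\in W^{1,2}(M)$. At density points of $\{G\le s\}$ we have $|\nabla f|\le2s$, so $|\nabla f|\le2G$ almost everywhere. Hence
$$\Lambda(f,\lz)\le5\mu\{G>\lz\}+4\lz^{-2}\int_{\{G\le\lz\}}G^2\,d\mu.$$
Integrate against $\lz^{q-1}d\lz$ and apply Theorem \ref{main}.
\end{proof}

Under doubling and an $L^r$-Poincar\'e inequality with $r<q$, one may take for $G$ a multiple of the $L^r$ maximal function of $|\nabla f|$. This recovers the reverse inequality of \cite{AC} in the range $r<q<2$.

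Recall that a L\'evy exponent is a continuous function $\psi$ on $\mathbb R^n$ such that $e^{-t\psi}$ is the Fourier transform of a probability measure for every $t>0$.

\begin{cor}\label{euclid}
\begin{enumerate}
\item[\rm(i)] Let $L=-\operatorname{div}A\nabla$ on $\mathbb R^n$, where $A$ is real, symmetric and measurable, and $\kappa^{-1}I\le A\le\kappa I$. Then $\|L^{1/2}f\|_q\sim\|\nabla f\|_q$ on $C_c^\infty(\mathbb R^n)$, with constants depending only on $q$ and $\kappa$.
\item[\rm(ii)] Let $\psi_1,\psi_2$ be L\'evy exponents with $|\psi_1|\le|\psi_2|$. Then $\psi_1/\psi_2$, taken to be $0$ where $\psi_2=0$, is an $L^p$ Fourier multiplier for every $1<p<\infty$. Its norm is bounded in terms of $p$ alone.
\end{enumerate}
\end{cor}
\begin{proof}
(i) Both $L^{1/2}$ and $(-\Delta)^{1/2}$ are admissible, and they are comparable on $L^2$. Apply Theorem \ref{general} (ii) in both directions. Then use Stein's dimension-free equivalence $\|(-\Delta)^{1/2}f\|_q\sim\|\nabla f\|_q$ from \cite{Ste}.

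(ii) The operators with symbols $\psi_1$ and $\psi_2+\ez$ are admissible, and $|\psi_1|\le|\psi_2+\ez|$ because $\Re\psi_2\ge0$. So $\psi_1/(\psi_2+\ez)$ is an $L^q$ multiplier of norm at most $C_q$. Let $\ez\to0$, and use duality for $p>2$.
\end{proof}

With constants depending on $n$, part (i) is in \cite{AT}. A dimension-free bound for $\nabla L^{-1/2}$ is in \cite{Ouh}. Part (ii) should be compared with the theorem of Ba\~nuelos and Bogdan \cite{BB}, which gives the constant $\max\{p,p'\}-1$ but needs domination of the L\'evy measures instead of the symbols.

\begin{rem}\label{sharp}\rm
Let $X=\{x,y\}$ with $\mu\{x\}=\ez$ and $\mu\{y\}=1$. Let $L_1$ and $L_2$ be associated with the Dirichlet forms $|f(x)|^2$ and $|f(x)|^2+|f(x)-f(y)|^2$. Then $S_i=L_i^{1/2}$ satisfy the hypotheses of Theorem \ref{general} (ii). For $f=(1,2)$ we have $L_2f=(0,1)$, so the moment inequality gives
$$\|S_2f\|_p\lesssim\|f\|_p^{1/2}\|L_2f\|_p^{1/2}\lesssim1.$$
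On the other hand, $\|S_1f\|_p=\ez^{1/p-1/2}$, which is unbounded as $\ez\to0$ when $p>2$.
\end{rem}

\section{Stability under changes of geometry}
\subsection{Quasi-isometries}
\begin{proof}[Proof of Theorem \ref{invariance} (i)]
The two measures are comparable, and so are the two Dirichlet integrals. For $0<\alpha<1/2$, the spectral theorem gives
$$\|\L^\alpha f\|_2^2=c_\alpha\int_0^\infty t^{-2\alpha-1}\inf_{g\in W^{1,2}}\big(\|f-g\|_2^2+t\|\nabla g\|_2^2\big)\,dt.$$
Hence, for $0<\alpha\le1/2$, the operators $\L^\alpha$ and $\L'^\alpha$ have the same domain, and $\|\L^\alpha f\|_2\sim\|\L'^\alpha f\|_2$. Their functionals $\Lambda^S$ are therefore comparable, and Theorem \ref{general} (i) applies.
\end{proof}

\subsection{Rough isometries}
\begin{proof}[Proof of Theorem \ref{invariance} (ii)]
We use the discretization of \cite{Kan,CSC}. In bounded geometry, balls of any fixed radius have volume comparable to $1$ and support uniform $L^s$-Poincar\'e inequalities for $1\le s<\infty$; see \cite{SC}.

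Let $\Phi:M\to M'$ be a rough isometry and $\Psi$ a rough inverse. Take a maximal $1$-separated set $Y\subset M'$ and a smooth partition of unity $(\eta_y)_{y\in Y}$, with $\eta_y$ supported in $B(y,2)$ and $|\nabla\eta_y|\lesssim1$. The balls $B_y=B(\Psi(y),1)\subset M$ have bounded overlap. For a function $f$ on $M$, put
$$Tf=\sum_{y\in Y}f_{B_y}\eta_y.$$
Define $T'$, from functions on $M'$ to functions on $M$, by exchanging the roles of the manifolds. Both maps preserve $C_c^\infty$ and are bounded on $L^s$. The local Poincar\'e inequalities give, for $1\le s<\infty$,
\begin{equation}\label{kanai}
\|\nabla Tf\|_s\lesssim\|\nabla f\|_s,\qquad\|\nabla T'v\|_s+\|v-TT'v\|_s\lesssim\|\nabla v\|_s.
\end{equation}
For the last bound, note that $TT'v(z)$ is an average of $v$ against a bounded probability density supported in $B(z,C)$.

{\bf Step 1.} We show that $U=\L'^{1/2}T$ satisfies \eqref{hyp} with $S=\L^{1/2}$. The $L^2$ bound follows from \eqref{kanai}.

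Let $a\in W^{1,2}(M)$, and let $E=\{a\ne0\}$ have finite measure. Call $y$ {\it light} if $\mu(E\cap B_y)\le\mu(B_y)/2$. The number of points that are not light is at most $C\mu(E)$. For a light point, H\"older's and Poincar\'e's inequalities give
$$|a_{B_y}|\lesssim\mu(E\cap B_y)^{1/2}\|\nabla a\|_{L^2(B_y)}.$$
Put $a_1=\sum_{y\ \rm light}a_{B_y}\eta_y$. Then $\|\nabla a_1\|_2\lesssim\|\nabla a\|_2$. By Lemma \ref{support}, $\|\L'^{1/2}\eta_y\|_1\lesssim1$. Hence
$$\|\L'^{1/2}a_1\|_1\lesssim\sum_{y\ \rm light}|a_{B_y}|\lesssim\mu(E)^{1/2}\|\nabla a\|_2.$$
The function $Ta-a_1$ vanishes outside a set of measure at most $C\mu(E)$, and $\|\nabla(Ta-a_1)\|_2\lesssim\|\nabla a\|_2$. Lemma \ref{support} gives the same bound for $\|\L'^{1/2}(Ta-a_1)\|_1$. This proves \eqref{hyp}. By Proposition \ref{transfer} and Theorem \ref{main},
$$\|\L'^{1/2}Tf\|_q\lesssim\|\L^{1/2}f\|_q,\qquad\forall f\in W^{1,2}(M).$$

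{\bf Step 2.} Suppose that $(RR_q)$ holds on $M$, and let $v\in C_c^\infty(M')$. By Step 1 and \eqref{kanai},
$$\|\L'^{1/2}TT'v\|_q\lesssim\|\L^{1/2}T'v\|_q\lesssim\|\nabla T'v\|_q\lesssim\|\nabla v\|_q.$$
By \eqref{bakry} and \eqref{kanai}, we also have $\|\L'^{1/2}(v-TT'v)\|_q\lesssim\|\nabla v\|_q$. Thus $(RR_q)$ holds on $M'$. The converse follows by symmetry.
\end{proof}

\subsection{Perturbation of the Riesz transform for $p>2$}
Following an idea of \cite{AC}, we combine the reverse inequality with a bound for a Hodge-type projection.

\begin{proof}[Proof of Theorem \ref{perturbation}]
In both cases $\g'$ is quasi-isometric to $\g$, hence complete. Primes on $\mu$, $\nabla$, $\L$ and $\R$ refer to $\g'$. Write $d\mu'=w\,d\mu$ and
$$\int|\nabla'u|_{\g'}^2\,d\mu'=\int\langle A\nabla u,\nabla u\rangle\,d\mu.$$
Put $\bA=A\oplus w$, a smooth, bounded and uniformly positive endomorphism of $TM\oplus\mathbb C$.

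For $0<\ez\le1$ let $D_\ez u=(\nabla u,\ez u)$. Given $F\in L^2(TM\oplus\mathbb C)$, set $\Pi_\ez^\bA F=D_\ez u$, where $u\in W^{1,2}$ solves
$$\langle\bA D_\ez u,D_\ez v\rangle=\langle F,D_\ez v\rangle,\qquad\forall v\in W^{1,2}.$$
The operator $\Pi_\ez^\bA$ is bounded and self-adjoint on $L^2$. We write $\Pi_\ez$ when $\bA=I$; this is an orthogonal projection. All bounds below are uniform in $\ez$.

{\bf Step 1: Reduction.} We claim that if $\Pi_\ez^\bA$ is bounded on $L^r$ for some $r\in[p',2)$, then $\g'$ satisfies $(R_{r'})$.

By interpolation, $\g$ satisfies $(R_{r'})$, and hence $(RR_r)$. By Theorem \ref{invariance} (i) and Lemma \ref{extend}, $(RR_r)$ holds for $\g'$ on $W^{1,2}$. Let $H\in L^2\cap L^r$ be a vector field, and let $D_\ez u_\ez=\Pi_\ez^\bA(wH,0)$. This means that $(\L'+\ez^2)u_\ez=(\nabla')^*H$, so
$$\L'^{1/2}u_\ez=\L'(\L'+\ez^2)^{-1}(\R')^*H\longrightarrow(\R')^*H\quad\text{in }L^2,\qquad\ez\to0.$$
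Since $\|\L'^{1/2}u_\ez\|_r\lesssim\|\nabla u_\ez\|_r\lesssim\|H\|_r$, the operator $(\R')^*$ is bounded on $L^r$. The claim follows by duality.

{\bf Step 2: The unperturbed projection.} We have $\Pi_\ez=Q_\ez Q_\ez^*$, where $Q_\ez=D_\ez(\L+\ez^2)^{-1/2}$. On every $L^s$, the operator $\ez(\L+\ez^2)^{-1/2}$ is a contraction. The operator $\L^{1/2}(\L+\ez^2)^{-1/2}$ has norm at most $2$ there, by the binomial series for $(1-z)^{1/2}$ with $z=\ez^2(\L+\ez^2)^{-1}$.

Thus $(R_p)$ and \eqref{riesz} bound $Q_\ez$ on $L^p$ and on $L^{p'}$. Hence $\Pi_\ez$ has norm at most $K$ on both spaces, where $K$ depends only on $p$ and $\|\R\|_{p\to p}$. Moreover, if $\|I-\bA\|_\infty\|\Pi_\ez\|_{r\to r}\le\theta<1$, then
\begin{equation}\label{neumann}
\Pi_\ez^\bA=\sum_{k\ge0}\big(\Pi_\ez(I-\bA)\big)^k\Pi_\ez
\end{equation}
converges on $L^2$ and on $L^r$.

{\bf Step 3: Proof of (i).} Multiplying $\bA$ by a positive constant only multiplies $\Pi_\ez^\bA$ by a constant. So we may assume that $\|I-\bA\|_\infty<1$. By interpolation, $\sup_\ez\|\Pi_\ez\|_{r\to r}\to1$ as $r\to2$. Now apply \eqref{neumann} and Step 1 with $r<2$ close to $2$.

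{\bf Step 4: Proof of (ii).} Let $E$ be the compact set, and let $\bA_0=I$ on $E$ and $\bA_0=\bA$ elsewhere. If $\delta$ is small, then $K\|I-\bA_0\|_\infty\le1/2$. By \eqref{neumann}, $\Pi_\ez^{\bA_0}$ is bounded on $L^p$ and on $L^{p'}$. Since
$$\Pi_\ez^\bA=\Pi_\ez^{\bA_0}+\Pi_\ez^{\bA_0}(\bA_0-\bA)\Pi_\ez^\bA,$$
we obtain
\begin{equation}\label{local}
\|\Pi_\ez^\bA F\|_r\lesssim\|F\|_r+\|\chi_E\Pi_\ez^\bA F\|_r,\qquad r\in\{p,p'\}.
\end{equation}

Let $F\in L^p$ be supported in $E$, and let $D_\ez u=\Pi_\ez^\bA F$. Then $\|D_\ez u\|_2\lesssim\|F\|_2\lesssim\|F\|_p$. Let $c$ be the mean of $u$ on a connected, relatively compact, smooth neighbourhood $O$ of $E$. Then
$$\|u-c\|_{L^2(O)}+\ez|c|\lesssim\|D_\ez u\|_2.$$
The interior $W^{1,p}$ estimate for elliptic equations with smooth coefficients, applied to $u-c$, gives $\|\chi_ED_\ez u\|_p\lesssim\|F\|_p$.

By \eqref{local}, $\Pi_\ez^\bA\chi_E$ is bounded on $L^p$. Its adjoint $\chi_E\Pi_\ez^\bA$ is therefore bounded on $L^{p'}$. By \eqref{local} again, so is $\Pi_\ez^\bA$. Step 1, with $r=p'$, gives $(R_p)$ for $\g'$.
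\end{proof}

\section{Manifolds with mixed ends}
We now prove Theorem \ref{ends}. The idea is to approximate a function separately on each $M_i$ and to join the approximants across the center. For large $\lz$ they nearly agree there. For small $\lz$ we force them to vanish there, and the cost is summed by a discrete Hardy inequality, which fails exactly when $q=n_i$.

\subsection{Reduction}
For each $i$, fix a connected, relatively compact, smooth open set $N_i\subset M_i$ containing $K_i$. Fix $\zeta_i\in C^\infty(M_i)$, with $0\le\zeta_i\le1$, that vanishes near $K_i$ and equals $1$ outside a compact subset of $N_i$. We also regard $\zeta_i$ as a function on $M$ supported in $E_i$. Let $N\subset M$ be a connected, relatively compact, smooth open set containing $E_0$ and every $N_i\setminus K_i$.

For a function $v$ on $M$, define a function on $M_i$ by
$$v^{(i)}=v_N+\zeta_i(v-v_N).$$
It equals $v$ outside $N_i$. The Poincar\'e inequality on $N$ gives
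\begin{equation}\label{transplant}
\|\nabla v^{(i)}\|_s+\big|(v^{(i)})_{N_i}-v_N\big|\lesssim\|\nabla v\|_s,\qquad s\in\{q,2\}.
\end{equation}

Let $f\in C_c^\infty(M)$ with $\|\nabla f\|_q=1$, and put $c=f_N$. Write
$$f=f_0+\tilde f,\qquad\tilde f=c+\sum_i\zeta_i(f^{(i)}-c),\qquad f_0=\Big(1-\sum_i\zeta_i^2\Big)(f-c).$$
The function $f_0$ is supported in $N$, and $\|f_0\|_{W^{1,q}}\lesssim1$. On a compact neighbourhood of $\overline N$, doubling and the $L^1$-Poincar\'e inequality hold at small scales. So Corollary \ref{hajlasz} applies to $f_0$, with $G$ a multiple of $|f_0|$ plus the local maximal function of $|\nabla f_0|$. This gives $\|\L^{1/2}f_0\|_q\lesssim1$.

By Theorem \ref{main} and \eqref{dyadic}, sufficiency in Theorem \ref{ends} reduces to
\begin{equation}\label{goal}
\sum_j2^{jq}\Lambda(\tilde f,2^j)\lesssim1.
\end{equation}

By $(RR_q)$ on $M_i$, Theorem \ref{main} and \eqref{approx}, there are $g_{ij}\in W^{1,2}(M_i)$ and $m_j>0$ such that
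\begin{equation}\label{gij}
\mu_i\{f^{(i)}\ne g_{ij}\}\le m_j,\qquad\|\nabla g_{ij}\|_2\le2^jm_j^{1/2},\qquad\sum_j2^{jq}m_j\lesssim1.
\end{equation}
Since $f^{(i)}$ has compact support, we may take $g_{ij}=0$ for all sufficiently negative $j$ without affecting \eqref{gij}. Put $c_{ij}=(g_{ij})_{N_i}$.

\subsection{Estimates on the parabolic ends}
Let $M_i$ be of type (ii), and write $n=n_i$. Put
$$h_i(R)=\begin{cases}R^{2-n},&n<2,\\ \log R,&n=2,\end{cases}\qquad
\Phi_i(s)=\begin{cases}s^n,&n<2,\\ s^2/\log(e+s),&n=2.\end{cases}$$
Fix $R_0\ge e$ such that $N_i\subset B_i(o_i,R_0^{1/2}/2)$ for every $M_i$ of type (ii). An elementary computation gives
\begin{equation}\label{inf}
1+\Phi_i(s)\sim\inf_{R\ge R_0}\big(R^n+s^2/h_i(R)\big),\qquad\forall s\ge0.
\end{equation}

\begin{lem}\label{capacity}
Let $M_i$ be of type {\rm(ii)}.
\begin{enumerate}
\item[\rm(a)] If $R\ge R_0$ and $v\in W^{1,2}_{\rm loc}(M_i)$ vanishes on at least half of $B_i(o_i,R)$, then $|v_{N_i}|^2\lesssim h_i(R)\|\nabla v\|_2^2$.
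\item[\rm(b)] For $a\in W^{1,2}(M_i)$ and $\lz>0$,
$$\Phi_i(|a_{N_i}|/\lz)\lesssim1+\mu_i\{a\ne0\}+\lz^{-2}\|\nabla a\|_2^2.$$
\item[\rm(c)] For each $s\ge0$ there is $\phi\in W^{1,2}(M_i)$, equal to $1$ on $N_i$, such that
$$\mu_i\{\phi\ne0\}+s^2\|\nabla\phi\|_2^2\lesssim1+\Phi_i(s).$$
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $u$ be the product of $v$ with a $(2/R)$-Lipschitz cut-off that equals $1$ on $B_i(o_i,R/2)$ and vanishes outside $B_i(o_i,R)$. The Poincar\'e inequality gives
$$\|\nabla u\|_2^2+R^{-2}\|u\|_2^2\lesssim\|\nabla v\|_2^2.$$
By $(LY)$,
$$\big\langle(\L_i+R^{-2})^{-1}\chi_{N_i},\chi_{N_i}\big\rangle\lesssim\int_0^\infty e^{-t/R^2}\min\{1,t^{-n/2}\}\,dt\lesssim h_i(R).$$
Now estimate $\langle u,\chi_{N_i}\rangle$ by the Cauchy--Schwarz inequality.

(b) We may assume that $\mu_i\{a\ne0\}<\infty$. Choose $R\ge R_0$ with $V_i(o_i,R)\ge2\mu_i\{a\ne0\}$ and $R^n\lesssim1+\mu_i\{a\ne0\}$. Then use (a) and \eqref{inf}.

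(c) For $R\ge R_0$ there is a Lipschitz function $\phi$ that equals $1$ on $N_i$, vanishes outside $B_i(o_i,R)$, and satisfies $\|\nabla\phi\|_2^2\lesssim1/h_i(R)$. If $n<2$, take it linear in the distance to $o_i$ between $R/2$ and $R$. If $n=2$, take it logarithmic between $R^{1/2}$ and $R$. Then use \eqref{inf}.
\end{proof}

For $M_i$ of type (i), put $\Phi_i(s)=s^2$. Part (c) then holds with a fixed cut-off $\phi$.

\subsection{Estimate at the large levels}
We have $f^{(i)}=c$ on the set $\{\zeta_i=0\}\subset N_i$, which has positive measure. By \eqref{gij}, there is an integer $j_0$, independent of $f$, such that $g_{ij}=c$ on at least half of this set for all $i$ and all $j\ge j_0$. Hence
\begin{equation}\label{center}
\|g_{ij}-c\|_{L^2(N_i)}\lesssim\|\nabla g_{ij}\|_2,\qquad\forall j\ge j_0.
\end{equation}
The function $c+\sum_i\zeta_i(g_{ij}-c)\in W^{1,2}(M)$ differs from $\tilde f$ on a set of measure at most $\ell m_j$. By \eqref{center}, its gradient has $L^2$ norm at most $C2^jm_j^{1/2}$. Thus $\Lambda(\tilde f,2^j)\lesssim m_j$ for $j\ge j_0$, which settles this part of \eqref{goal}.

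If $M_i$ is non-parabolic, then
\begin{equation}\label{nonpar}
|c_{ij}|\lesssim\|\nabla g_{ij}\|_2\le2^jm_j^{1/2},\qquad\forall j\in\mathbb Z.
\end{equation}
Such an $M_i$ exists. So \eqref{center} and \eqref{nonpar} with $j=j_0$ give $|c|\lesssim1$, and then $|c_{ij_0}|\lesssim1$ for every $i$.

\subsection{Estimate at the small levels}
For $j<j_0$, let $\phi_{ij}$ be given by Lemma \ref{capacity} (c) with $s=2^{-j}|c_{ij}|$, and put
$$g_j=\sum_i\zeta_i(g_{ij}-c_{ij}\phi_{ij})\in W^{1,2}(M).$$
Then $g_j=\tilde f$ outside $N$ and the sets $\{\phi_{ij}\ne0\}$ and $\{f^{(i)}\ne g_{ij}\}$. On the support of $\nabla\zeta_i$ we have $\phi_{ij}=1$, so the Poincar\'e inequality on $N_i$ controls the term $(g_{ij}-c_{ij})\nabla\zeta_i$ in $\nabla g_j$. Therefore
$$\Lambda(\tilde f,2^j)\lesssim1+m_j+\sum_i\Phi_i(2^{-j}|c_{ij}|).$$
It remains to show that, for each $i$,
\begin{equation}\label{hardy}
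\sum_{j<j_0}2^{jq}\Phi_i(2^{-j}|c_{ij}|)\lesssim1.
\end{equation}

For type (i), this follows from \eqref{nonpar}. For type (ii), put $e_j=2^{-j}|c_{i,j+1}-c_{ij}|$. Lemma \ref{capacity} (b), applied to $g_{i,j+1}-g_{ij}$, gives $\Phi_i(e_j)\lesssim1+m_j+m_{j+1}$. Hence
\begin{equation}\label{ej}
\sum_{j<j_0}2^{jq}\Phi_i(e_j)\lesssim1.
\end{equation}

{\bf Case 1: $n_i<q$.} Choose $\gamma>0$ with $(1+\gamma)n_i<q$. Since $|c_{ij_0}|\lesssim1$,
$$2^{-j}|c_{ij}|\lesssim2^{-j}+\sum_{0\le k<j_0-j}2^ke_{j+k}\lesssim2^{-j}+\sup_{0\le k<j_0-j}2^{(1+\gamma)k}e_{j+k}.$$
Consequently,
$$\Phi_i(2^{-j}|c_{ij}|)\lesssim2^{-jn_i}+\sum_{0\le k<j_0-j}2^{(1+\gamma)n_ik}\Phi_i(e_{j+k}).$$
Multiply by $2^{jq}$ and sum over $j<j_0$. Then \eqref{hardy} follows from \eqref{ej}.

{\bf Case 2: $n_i>q$.} Choose $\sigma\in(q,n_i)$ and $\gamma>0$ with $(1-\gamma)\sigma>q$. The function $\Phi_i$ is increasing and doubling, and $\Phi_i(\theta s)\lesssim\theta^\sigma\Phi_i(s)$ for $0<\theta\le1$. Since $c_{ij}=0$ for all sufficiently negative $j$,
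$$2^{-j}|c_{ij}|\le\sum_{k\ge1}2^{-k}e_{j-k}\lesssim\sup_{k\ge1}2^{-(1-\gamma)k}e_{j-k}.$$
Consequently,
$$\Phi_i(2^{-j}|c_{ij}|)\lesssim\sum_{k\ge1}2^{-(1-\gamma)\sigma k}\Phi_i(e_{j-k}),$$
and \eqref{hardy} follows from \eqref{ej} as before.

This proves \eqref{goal} when $q$ differs from every $n_i$.

\subsection{Completion of the proof}
Suppose now that $q=n_i$ for some $M_i$ of type (ii). Let $\rho$ be the distance to $o_i$ in $M_i$. For large $R$, define on $M$
$$f_R=\zeta_i\min\Big\{1,\Big(2-\frac{\log\rho}{\log R}\Big)_+\Big\}.$$
Since $V_i(o_i,r)\sim r^q$, we have
$$\|\nabla f_R\|_q^q\lesssim1+(\log R)^{1-q}\lesssim1.$$

Fix $\lz_0\le1/R_0$ such that $V_i(o_i,1/\lz_0)\ge4\mu_i(N_i)$. We claim that
\begin{equation}\label{lower}
\Lambda(f_R,\lz)\gtrsim\lz^{-q},\qquad R^{-1}\le\lz\le\lz_0.
\end{equation}
Let $g\in W^{1,2}(M)$. If $\mu\{f_R\ne g\}\ge V_i(o_i,1/\lz)/4$, this term alone is at least a multiple of $\lz^{-q}$. Otherwise, $v=1-g^{(i)}$ vanishes on at least half of $B_i(o_i,1/\lz)$.

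Apply \eqref{transplant} on a non-parabolic summand to get $|g_N|\lesssim\|\nabla g\|_2$. Apply it on $M_i$ to get $|v_{N_i}|\ge1-C\|\nabla g\|_2$. Lemma \ref{capacity} (a) now gives
$$1\lesssim\big(1+h_i(1/\lz)\big)\|\nabla g\|_2^2\lesssim\lz^{q-2}\|\nabla g\|_2^2.$$
Thus $\lz^{-2}\|\nabla g\|_2^2\gtrsim\lz^{-q}$, which proves \eqref{lower}.

By \eqref{lower} and Theorem \ref{main}, $\|\L^{1/2}f_R\|_q^q\gtrsim\log(\lz_0R)$, which tends to infinity with $R$. By Lemma \ref{extend}, $(RR_q)$ fails on $M$. Theorem \ref{ends} is proved. \qed

\end{document}
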